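\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sn}{\operatorname{sn}}

\begin{document}

\title[Volume of four-manifolds with convex boundary]{A sharp volume bound for four-manifolds with positive Ricci curvature and uniformly convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact four-manifold with $\Ric\ge 3$, whose boundary has principal curvatures at least $\cot R>0$, has volume at most that of a geodesic ball of radius $R$ in the unit sphere. Only the ball attains equality. The same comparison holds with hyperbolic balls when $\coth^2R\ge 3/2$. Both statements follow from a sharp inequality between volume and boundary area, obtained from a Sobolev inequality on the boundary.
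\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a compact Riemannian manifold with $\Ric\ge n-1$ and convex boundary. Bishop's comparison theorem, applied at a boundary point, bounds the volume of $M$ by that of a hemisphere. This argument does not take into account how convex the boundary is. If the principal curvatures are at least $\kappa>0$, the natural model is a smaller spherical cap. More generally, one can ask the following.

\medskip
\textbf{Question 1}: Suppose that $\Ric\ge (n-1)K$ and that the principal curvatures of $\partial M$ are at least $\kappa>0$. Let $B$ be a geodesic ball in the simply connected space form of curvature $K$ whose boundary has principal curvatures $\kappa$. Is $|M|\le |B|$?
\medskip

For surfaces this follows from the Gauss--Bonnet theorem together with the Heintze--Karcher inequality. For $K=0$, Wang \cite{Wang} conjectured the stronger bound $|\partial M|\le|\partial B|$. He proved it for $n=3$, using the eigenvalue estimate of C.~Y.~Xia \cite{Xia} and Hersch's inequality. C.~Xia and Zheng \cite{XZ} recently obtained the corresponding isoperimetric comparison, again for $K=0$ and $n=3$. In positive curvature Wang proposed the following.

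\begin{conjecture}[\cite{Wang}]
If $\Ric\ge n-1$ and $\partial M$ is convex, then $|\partial M|\le |S^{n-1}|$.
\end{conjecture}

The eigenvalue method does not carry over to this setting. The estimate of Choi and Wang \cite{CW} gives only $\lambda_1(\partial M)\ge (n-1)/2$. Li and Zhao \cite{LZ} showed that the bound $\lambda_1(\partial M)\ge n-1$ fails even near the round hemisphere. We know of no earlier answer to Question 1 with $K\neq0$ and $n\ge3$.

In this paper we answer Question 1 in dimension four for every spherical cap, and for hyperbolic balls up to an explicit radius. We write $h$ for the second fundamental form of the boundary, with the sign that makes it positive for a Euclidean ball.

\begin{theorem}\label{main}
Let $M^4$ be a compact connected Riemannian manifold with nonempty smooth boundary, satisfying $\Ric\ge 3K$ and $h\ge\kappa$. Suppose that either
\begin{itemize}
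\item[(i)] $K=1$ and $\kappa=\cot R$, where $0<R<\pi/2$; or
\item[(ii)] $K=-1$ and $\kappa=\coth R\ge\sqrt{3/2}$.
\end{itemize}
Let $B_R$ be a geodesic ball of radius $R$ in $S^4$ or $\mathbb H^4$, respectively. Then $|M|\le|B_R|$, with equality if and only if $M$ is isometric to $B_R$.
\end{theorem}

This is a consequence of the next inequality, which takes the place of the Gauss--Bonnet theorem. It assumes nothing about the topology or the sectional curvature of $M$.

\begin{theorem}\label{GB}
Let $M^4$ be a compact connected Riemannian manifold with nonempty smooth boundary, satisfying $\Ric\ge 3K$ and $h\ge\kappa$. Suppose that $K=1$ and $\kappa\ge0$, or that $K=-1$ and $\kappa>1$. Then
\begin{equation}\label{eq:GB}
3|M|+(2\kappa^3+3K\kappa)\,|\partial M|\le 4\pi^2 .
\end{equation}
Equality holds for the corresponding geodesic ball in $S^4$ or $\mathbb H^4$.
\end{theorem}

These results fall short of a complete answer. We do not settle Question 1 in other dimensions or for larger hyperbolic balls. We obtain Conjecture 1.1 in dimension four only when the boundary is sufficiently convex (Corollary \ref{area}).

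The main step is a sharp Sobolev inequality on $\partial M$. As in \cite{CW} and \cite{Xia}, we solve a boundary value problem and apply Reilly's formula \cite{Reilly}. Here the test function enters as the weight in a Robin eigenvalue problem, and the formula is applied to the logarithm of the first eigenfunction. In dimension four, completing one square then removes the eigenfunction from the estimate.

The interior computation is a version of the conformal invariance of $\int\sigma_2$ in dimension four; see Gursky \cite{Gursky}, and Chen \cite{Chen} for manifolds with boundary. It is also close to Colding's identities for Green's functions \cite{Colding}. The plan of bounding size by concentrating test functions in a Sobolev inequality is that of Wang \cite{Wang}, who proposed it for a trace inequality. The concentration argument is due to Aubin \cite{Aubin}.

The paper is organized as follows. Section 2 recalls the comparison results we need and proves the integral identity. Section 3 contains the Sobolev inequality. In Section 4 we prove Theorems \ref{main} and \ref{GB}.

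\section{An integral identity in dimension four}

Throughout, $(M^4,g)$, $K$ and $\kappa$ satisfy the hypotheses of Theorem \ref{GB}. Let $\Sigma=\partial M$, with outward unit normal $\nu$. Then $h(X,Y)=\langle D_X\nu,Y\rangle$ and $H=\operatorname{tr}h\ge3\kappa$. We write $D$, $D^2$, $\Delta$ for the gradient, Hessian and Laplacian of $M$, and $\nabla$ for the gradient of $\Sigma$.

Put $\sn=\sin$ if $K=1$ and $\sn=\sinh$ if $K=-1$. Define $R>0$ by $\kappa=\sn'R/\sn R$, with $R\le\pi/2$ when $K=1$. The model ball satisfies
\begin{equation}\label{model}
|\partial B_R|=2\pi^2\sn^3R,\qquad |B_R|=2\pi^2\int_0^R\sn^3t\,dt .
\end{equation}
The following standard facts use only $\Ric\ge3K$ and $H\ge3\kappa$.

\begin{lemma}[Heintze--Karcher \cite{HK}, Kasue \cite{Kasue1,Kasue2}]\label{comp}
Let $d$ be the distance to $\Sigma$.
\begin{itemize}
\item[(a)] We have $\Delta d\le-3\kappa$ in the sense of distributions in the interior of $M$.
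\item[(b)] We have $\max d\le R$, with equality only if $M$ is isometric to $B_R$.
\item[(c)] We have $\displaystyle |M|\le|\Sigma|\int_0^{\max d}\Big(\frac{\sn(R-t)}{\sn R}\Big)^3dt$.
\end{itemize}
\end{lemma}

\begin{lemma}[Reilly's formula \cite{Reilly}]\label{reilly}
For $w\in C^\infty(M)$ and $q=\partial w/\partial\nu$,
\[
\int_M\Big[(\Delta w)^2-|D^2w|^2-\Ric(Dw,Dw)\Big]
=\int_\Sigma\Big[-2\langle\nabla q,\nabla w\rangle+Hq^2+h(\nabla w,\nabla w)\Big].
\]
\end{lemma}

\begin{proposition}\label{identity}
Let $u\in C^\infty(M)$ be positive, with $\Delta u=2Ku$. Set $w=-\log u$, $q=\partial w/\partial\nu$ and
\[
S=D^2w+dw\otimes dw-\tfrac12\big(|Dw|^2-K\big)g .
\]
Then
\begin{align}\label{eq:id}
0={}&3|M|+\int_M\Big[|S|^2+(\Ric-3Kg)(Dw,Dw)\Big]\\
&+\int_\Sigma\Big[-2\langle\nabla q,\nabla w\rangle+h(\nabla w,\nabla w)-q|\nabla w|^2+Hq^2-q^3+3Kq\Big].\notag
\end{align}
\end{proposition}

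\begin{proof}
Write $e=|Dw|^2$ and $b=D^2w(Dw,Dw)$. The equation for $u$ becomes $\Delta w=e-2K$. Thus $D^2w+dw\otimes dw$ has trace $2(e-K)$. Since the dimension is four, $S$ is its trace-free part, and
\[
|S|^2=|D^2w|^2+2b+e^2-(e-K)^2=|D^2w|^2+2b+2Ke-K^2 .
\]
It follows that
\[
(\Delta w)^2-|D^2w|^2-3Ke=e^2-5Ke+3K^2+2b-|S|^2 .
\]
On the other hand,
\[
\dv\big((e-3K)Dw\big)=2b+(e-3K)(e-2K)=e^2-5Ke+6K^2+2b .
\]
Since $K^2=1$, we obtain
\[
(\Delta w)^2-|D^2w|^2-3Ke=\dv\big((e-3K)Dw\big)-3-|S|^2 .
\]
The divergence integrates to $\int_\Sigma q\,(|\nabla w|^2+q^2-3K)$. Substituting into Lemma \ref{reilly} gives \eqref{eq:id}.
\end{proof}

\section{A Sobolev inequality on the boundary}

We first produce a solution $u$ for which $\kappa-q$ is a constant multiple of a prescribed positive function.

\begin{lemma}\label{robin}
For every positive $f\in C^\infty(\Sigma)$ there are a constant $\mu>0$ and a positive function $u\in C^\infty(M)$ such that
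\begin{equation}\label{eq:robin}
\begin{cases}
\Delta u=2Ku&\text{in }M,\\[2pt]
\dfrac{\partial u}{\partial\nu}+\kappa u=\mu f^2u&\text{on }\Sigma .
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
We claim that the quadratic form
\[
Q(v)=\int_M\big(|Dv|^2+2Kv^2\big)+\kappa\int_\Sigma v^2
\]
is coercive on $H^1(M)$. This is clear if $K=1$.

Suppose $K=-1$, so that $\kappa>1$. The function $d$ is smooth near $\Sigma$ and satisfies $\partial d/\partial\nu=-1$. Testing Lemma \ref{comp}(a) against $v^2$ therefore gives
\[
3\kappa\int_Mv^2\le\int_\Sigma v^2+2\int_Mv\langle Dv,Dd\rangle
\le\int_\Sigma v^2+\int_M\big(v^2+|Dv|^2\big).
\]
Hence $Q(v)\ge3(\kappa-1)\int_Mv^2$. Since also $\int_M|Dv|^2\le Q(v)+2\int_Mv^2$, the claim follows.

Now minimize $Q$ subject to $\int_\Sigma f^2v^2=1$. The trace map $H^1(M)\to L^2(\Sigma)$ is compact, so the minimum $\mu$ is positive and is attained by some $u$. Replacing $u$ by $|u|$, we may take $u\ge0$. Then $u$ is a weak solution of \eqref{eq:robin}, and it is smooth up to the boundary by elliptic regularity.

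The strong maximum principle gives $u>0$ in the interior. At a boundary zero of $u$, the boundary condition would give $\partial u/\partial\nu=0$, contrary to the Hopf lemma. Thus $u>0$ on $M$.
\end{proof}

\begin{theorem}\label{sobolev}
For every positive $f\in C^\infty(\Sigma)$,
\begin{equation}\label{eq:sob}
3|M|+(2\kappa^3+3K\kappa)|\Sigma|\le
2\,\frac{\Big(\int_\Sigma\big[\frac43|\nabla f|^2+(\kappa^2+K)f^2\big]\Big)^{3/2}}{\big(\int_\Sigma f^6\big)^{1/2}} .
\end{equation}
\end{theorem}

\begin{proof}
Take $u$ and $\mu$ from Lemma \ref{robin}, and put $y=\mu f^2>0$. For $w=-\log u$, the boundary condition reads $q=\kappa-y$. Using $\Ric\ge3K$, $h\ge\kappa$ and $H\ge3\kappa$ in \eqref{eq:id}, we find
\[
0\ge3|M|+\int_\Sigma\Big[2\langle\nabla y,\nabla w\rangle+y|\nabla w|^2+3\kappa q^2-q^3+3Kq\Big].
\]
The terms containing $w$ satisfy
\[
2\langle\nabla y,\nabla w\rangle+y|\nabla w|^2
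=y\Big|\nabla w+\frac{\nabla y}{y}\Big|^2-\frac{|\nabla y|^2}{y}\ge-4\mu|\nabla f|^2 .
\]
Expanding the remaining terms with $q=\kappa-y$ gives
\[
3\kappa q^2-q^3+3Kq=2\kappa^3+3K\kappa-3(\kappa^2+K)y+y^3 .
\]
Set
\[
A=\int_\Sigma\Big[\tfrac43|\nabla f|^2+(\kappa^2+K)f^2\Big],\qquad P=\int_\Sigma f^6 .
\]
Both are positive, and we have shown that
\[
3|M|+(2\kappa^3+3K\kappa)|\Sigma|\le3A\mu-P\mu^3 .
\]
We need no estimate for the eigenvalue $\mu$, because the right side is at most $2A^{3/2}P^{-1/2}$ for every $\mu>0$. This proves \eqref{eq:sob}.
\end{proof}

\begin{remark}\label{sharp}
Let $c=\sn'R$, so that $K\sn^2R=1-c^2$. By \eqref{model},
\[
3|B_R|=2\pi^2(c^3-3c+2),\qquad
(2\kappa^3+3K\kappa)|\partial B_R|=2\pi^2(3c-c^3).
\]
The sum is $4\pi^2$. Since $\kappa^2+K=\sn^{-2}R$, inequality \eqref{eq:sob} for $M=B_R$ is the sharp Sobolev inequality of the round three-sphere $\partial B_R$.
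\end{remark}

\section{The volume comparison theorem}

\begin{proof}[Proof of Theorem \ref{GB}]
We let $f$ concentrate at a point of $\Sigma$. Let $\varphi\in C_c^\infty(\mathbb R^3)$ be nonnegative and not identically zero. In normal coordinates $x$ at a point of $\Sigma$, set
\[
f_\varepsilon=\varepsilon^{-1/2}\varphi(x/\varepsilon)+\varepsilon ,
\]
extending the first term by zero. For small $\varepsilon>0$ this is a smooth positive function on $\Sigma$. As $\varepsilon\to0$,
\[
\int_\Sigma|\nabla f_\varepsilon|^2\to\int_{\mathbb R^3}|\nabla\varphi|^2,\qquad
\int_\Sigma f_\varepsilon^6\to\int_{\mathbb R^3}\varphi^6,\qquad
\int_\Sigma f_\varepsilon^2\to0 .
\]
Theorem \ref{sobolev} therefore gives
\begin{equation}\label{eq:flat}
3|M|+(2\kappa^3+3K\kappa)|\Sigma|\le
2\Big(\tfrac43\int_{\mathbb R^3}|\nabla\varphi|^2\Big)^{3/2}\Big(\int_{\mathbb R^3}\varphi^6\Big)^{-1/2}.
\end{equation}

The function $\varphi_0=(1+|x|^2)^{-1/2}$ satisfies
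\[
\int_{\mathbb R^3}|\nabla\varphi_0|^2=\frac{3\pi^2}{4},\qquad \int_{\mathbb R^3}\varphi_0^6=\frac{\pi^2}{4}.
\]
Cutting it off between the radii $L$ and $2L$ changes each integral by $O(1/L)$. Use these cutoffs in \eqref{eq:flat} and let $L\to\infty$. The right side tends to $2\pi^3\cdot(2/\pi)=4\pi^2$, which proves \eqref{eq:GB}. Equality for $B_R$ was checked in Remark \ref{sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In both cases $a=2\kappa^3+3K\kappa$ is nonnegative. By Lemma \ref{comp}(b),(c) and \eqref{model},
\begin{equation}\label{eq:HK}
\frac{|M|}{|B_R|}\le\frac{|\Sigma|}{|\partial B_R|},
\end{equation}
and the inequality is strict unless $M$ is isometric to $B_R$. Theorem \ref{GB} and Remark \ref{sharp} now give
\[
4\pi^2\ge3|M|+a|\Sigma|\ge\frac{|M|}{|B_R|}\big(3|B_R|+a|\partial B_R|\big)=4\pi^2\frac{|M|}{|B_R|}.
\]
Hence $|M|\le|B_R|$. If equality holds and $a>0$, then \eqref{eq:HK} is an equality, so $M$ is isometric to $B_R$.

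It remains to treat equality when $a=0$, that is, when $K=-1$, $\kappa^2=3/2$ and $3|M|=4\pi^2$. For $s\ge1$ close to $1$, the metric $s^2g$ satisfies $\Ric\ge-3$ and has boundary principal curvatures at least $\kappa/s>1$. Theorem \ref{GB} applies to it, but is not sharp to first order in $s-1$. We therefore pass to a slightly smaller domain instead.

If $h>\kappa$ everywhere, then $h\ge\kappa'$ for some $\kappa'>\kappa$. The inequality already proved gives $|M|<|B_R|$, a contradiction. In general, let $p\in\Sigma$ be any point, and concentrate at $p$ as in the previous proof. This gives functions $f_j$ for which both sides of \eqref{eq:sob} tend to $4\pi^2$, with $\int_\Sigma f_j^6\to\pi^2/4$. By a diagonal choice, $f_j$ equals a constant $\varepsilon_j\to0$ outside balls shrinking to $p$.

Let $u_j,\mu_j,w_j,q_j,S_j$ be the associated objects. The proof of Theorem \ref{sobolev} shows that $\mu_j$ stays bounded and that every nonnegative term discarded there has integral tending to zero. Normalize $u_j$ to equal $1$ at a fixed interior point. By the Harnack inequality and Schauder estimates for the Robin problem, a subsequence converges smoothly on compact subsets of $M\setminus\{p\}$ to a positive function $u$. For $w=-\log u$ we obtain
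\[
q=\kappa,\qquad (H-3\kappa)q^2=0,\qquad S=0\qquad\text{away from }p .
\]
Since $h\ge\kappa>0$, it follows that $h=\kappa g$ on $\Sigma$.

Set $V=1/u$. The equation $S=0$ says that $D^2V=\psi g$, where $\psi=(|DV|^2+V^2)/(2V)$. Differentiating this expression gives $D\psi=DV$, so $D^2V=(V+C)g$ and $|DV|^2=V^2+2CV$ for a constant $C$.

In particular $V$ extends continuously to $p$. We have $V(p)=0$. Otherwise $u$ would be a bounded Lipschitz solution of the homogeneous Robin problem, giving $Q(u)=0$ and contradicting coercivity. Since $\Sigma$ is strictly convex, every point is joined to $p$ by a minimizing geodesic. Along it $V''=V+C$ and $V(0)=V'(0)=0$. Thus $V=C(\cosh r-1)$, where $r$ is the distance to $p$ and $C>0$.

It follows that $D^2\cosh r=(\cosh r)g$, so in polar coordinates at $p$ the metric is $dr^2+\sinh^2r\,g_{S^3}$. Hence $M$ has constant curvature $-1$. By the Gauss equation each component of $\Sigma$ has constant curvature $\kappa^2-1=\sinh^{-2}R$. Moreover $\Sigma$ is connected, since a shortest geodesic between two components would contradict $\Delta d\le-3\kappa<0$ for the two distance functions. Therefore $|\Sigma|\le|\partial B_R|$. So \eqref{eq:HK} is an equality, and $M$ is isometric to $B_R$.
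\end{proof}

\begin{corollary}\label{area}
Let $M^4$ satisfy $\Ric\ge3$ and $h\ge\kappa=\cot R>0$. Then
\[
|\partial M|<\frac{4\pi^2}{2\kappa^3+3\kappa}=\frac{2\,|\partial B_R|}{3\cos R-\cos^3R}.
\]
In particular, Conjecture 1.1 holds in dimension four whenever $2\kappa^3+3\kappa\ge2$, for example whenever $h\ge0.56$.
\end{corollary}

\begin{proof}
Drop the positive term $3|M|$ from \eqref{eq:GB}, and use Remark \ref{sharp} and $|S^3|=2\pi^2$.
\end{proof}

\end{document}
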